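\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Differentiability of Lyapunov exponents for products of random matrices}
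\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the Lyapunov exponents of an iid product of real $d\times d$ matrices depend on the matrices. Without a dominated splitting, the general theory gives at best H\"older continuity. We give two finite-time conditions on the law, both open in the weak topology, which imply $C^s$ regularity with an explicit $s$ that can be arbitrarily close to $d/2$. For $d\geq3$ it follows that, on an open and dense set of laws, all the exponents are continuously differentiable in the matrices and locally Lipschitz in the Wasserstein metric. This set contains finitely supported laws, and no arithmetic hypothesis is made. The conditions also hold on open sets of pairs of matrices with no dominated splitting. The proof uses a scale of Hilbert spaces built from the logarithmic cosine transform on the Grassmannian.
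\end{abstract}

\section{Introduction}

This paper concerns the regularity of the Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$ of a compactly supported probability measure $\mu$ on $G=\GL_d(\R)$. They are defined by
\[
\Lambda_k(\mu):=\lambda_1(\mu)+\dots+\lambda_k(\mu)=\lim_{n\to\infty}\frac1n\,\E\log\|\wedge^k(g_n\cdots g_1)\|,
\]
where the $g_i$ are independent with law $\mu$. The case we have most in mind is a finitely supported law $\mu=\sum_{i=1}^\ell w_i\delta_{A_i}$, for which the exponents are functions of the weights $w_i$ and the matrices $A_i$.

Simple exponents are analytic in the positive weights, by a theorem of Peres \cite{Peres}. The dependence on the matrices is more delicate. It is always continuous \cite{BV,AEV}. Ruelle \cite{Ruelle} proved that it is analytic in the presence of a dominated splitting. Without domination, the basic result is the H\"older continuity proved by Le Page \cite{LePage} for strongly irreducible and proximal laws; see \cite{DK,TV,Thiam} for extensions and quantitative versions. H\"older continuity cannot be improved in general. An example of Halperin \cite{ST} shows that the H\"older exponent can be arbitrarily small, and for $\SL_2(\R)$ Bezerra and Duarte \cite{BD} bound it above in terms of the ratio of entropy to Lyapunov exponent.

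More is known for the $2\times2$ transfer matrices of the Anderson--Bernoulli model, viewed as functions of the energy. The H\"older exponent tends to $1$ with vanishing coupling \cite{Bourgain12,HV}. For special algebraic couplings, Bourgain \cite{Bourgain14} obtained $C^r$ regularity by means of a spectral gap theorem. The arithmetic hypothesis there is destroyed by a general perturbation of the matrices.

These results leave open whether the exponents can be differentiable, or even Lipschitz, on an \emph{open} set of tuples $(A_1,\dots,A_\ell)$ with no dominated splitting. We prove that they can in every dimension $d\geq3$, already for $\ell=2$. We also prove that differentiability holds on an open and dense set of laws in the weak topology. To our knowledge, neither statement was known in any dimension.

\subsection{Abstract framework and statement of differentiability}

Fix $d\geq2$ and $1\leq k\leq d-1$. Let $X$ be the Grassmannian of $k$-planes in $\R^d$, and let $m$ be its $\mathrm O(d)$-invariant probability measure. For $x\in X$, let $\hat x\in\wedge^k\R^d$ be a unit vector representing $x$; it is defined up to sign. We write $\hat g=\wedge^kg$ and
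\[
\dist(x,y)=\|\hat x\wedge\hat y\|=\big(1-\langle\hat x,\hat y\rangle^2\big)^{1/2}\leq1 .
\]
This metric is comparable to the Riemannian one. We write $\mu^n$ for the law of $g_n\cdots g_1$, and $\mu^\top$ for the law of $g_1^\top$. For compact $\Sigma\subset G$, the space $\cP(\Sigma)$ of probability measures on $\Sigma$ carries the weak topology. This topology is induced by the Wasserstein distance $W_1$.

\subsubsection{Contraction on the Grassmannian}

For a probability measure $\nu$ on $G$ and $\alpha\in(0,1]$, set
\[
\cC_\alpha(\nu)=\sup_{x\neq y}\int\Big(\frac{\dist(gx,gy)}{\dist(x,y)}\Big)^\alpha\dee\nu(g).
\]

\begin{assumption}[Contraction on average]\label{as:C}
There are $a>0$, $\alpha\in(0,1]$ and $N\geq1$ such that $\cC_\alpha(\mu^N)<e^{-aN}$.
\end{assumption}

This is the condition behind Le Page's theorem. It holds for some $a>0$ whenever the support of $\mu$ is Zariski dense; see Section \ref{sec:check}.

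\subsubsection{Growth of densities}

Let $J_g$ be the density of $g_*m$ with respect to $m$. It is smooth in $(g,x)$. Set
\[
\cD(\nu)=\max\Big\{\sup_{x\in X}\int J_g(x)\,\dee\nu(g),\ \sup_{x\in X}\int J_{g^\top}(x)\,\dee\nu(g)\Big\}.
\]

\begin{assumption}[Growth of densities]\label{as:D}
There are $b>0$ and $N'\geq1$ such that $\cD(\mu^{N'})<e^{bN'}$.
\end{assumption}

Every compactly supported law satisfies this for some $b$. What matters is that $b$ be small compared with $a$. Both assumptions are open conditions on $\mu\in\cP(\Sigma)$, by Lemma \ref{lem:CD}.

\subsubsection{Main result}

By a \emph{smooth family} of laws we mean a family
\[
\mu_t=\int_\Omega w_t(\omega)\,\delta_{g_t(\omega)}\,\dee\mathbf P(\omega),
\]
where $(\Omega,\mathbf P)$ is a probability space and $t$ ranges over a ball about $0$ in some $\R^q$. We require that $w_t\geq0$ have mean one, and that $g_t(\omega)$ stay in a compact subset of $G$. We also require that $w_t$ and $g_t$ be smooth in $t$, with derivatives of each order bounded uniformly in $(t,\omega)$. For finitely supported laws, one may take the parameters to be the weights and all the matrix entries.

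\begin{theorem}\label{thm:main}
Let $\mu$ be compactly supported and satisfy Assumptions \ref{as:C} and \ref{as:D}. Put
\[
s_*=\frac d2\cdot\frac{2a}{2a+b}.
\]
\begin{enumerate}
\item[(i)] For every smooth family with $\mu_0=\mu$, there is a ball about $0$ on which $t\mapsto\Lambda_k(\mu_t)$ is of class $C^s$ for all $s<s_*$.
\item[(ii)] If $s_*>1$, then for every compact $\Sigma\subset G$ containing the support of $\mu$, the function $\Lambda_k$ is $W_1$-Lipschitz on a neighborhood of $\mu$ in $\cP(\Sigma)$.
\end{enumerate}
\end{theorem}

Call $\mu$ \emph{$s$-regular} if, for every $1\leq k\leq d-1$, it satisfies the two assumptions with $s_*>s$. This is an open condition. Since $\lambda_k=\Lambda_k-\Lambda_{k-1}$ and $\Lambda_d=\int\log|\det g|\,\dee\mu$, the theorem applies to each individual exponent of an $s$-regular law.

\begin{corollary}\label{cor:main}
Let $d\geq3$ and $1<s<d/2$.
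\begin{enumerate}
\item[(a)] Let $\Sigma\subset G$ be compact and equal to the closure of its interior. There is an open and dense set $\mathcal O\subset\cP(\Sigma)$ on which $\lambda_1,\dots,\lambda_d$ are locally $W_1$-Lipschitz. Along every smooth family with $\mu_0\in\mathcal O$, they are $C^s$ near $t=0$.
\item[(b)] There is a nonempty open set of pairs $(A_1,A_2)\in G^2$, none of which has a dominated splitting of any index, on which all the exponents of $\frac12(\delta_{A_1}+\delta_{A_2})$ are $C^s$ functions of $(A_1,A_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Laws with a bounded density are dense in $\cP(\Sigma)$, and they are $s$-regular by Proposition \ref{prop:ac}. So (a) holds with $\mathcal O$ the set of $s$-regular laws. Part (b) follows from Propositions \ref{prop:weak} and \ref{prop:dom}.
\end{proof}

\begin{remark}
Finitely supported laws are dense in $\mathcal O$. However, we do not claim density among tuples of a fixed length $\ell$.
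\end{remark}

\begin{remark}
For $d=2$ the theorem gives only H\"older exponents close to $1$, as in \cite{Bourgain12,HV}. We do not know whether the bound $d/2$ in Corollary \ref{cor:main} can be improved.
\end{remark}

\subsection{Comments on the proof of Theorem \ref{thm:main}}

We write $\Lambda_k$ as the limit of the expected growth $u_n$ at step $n+1$ of a uniformly distributed $k$-plane. Assumption \ref{as:C} makes this convergence exponentially fast. The main point is that the $C^{d/2}$ norm of $u_n$, as a function of the parameter, grows essentially no faster than $e^{bn/2}$. Interpolation between the two bounds gives the theorem. Interpolating a decaying estimate against a growing one is a standard device; for random transfer operators see \cite[Lemma 4.2]{BFP}.

Each derivative in the parameter costs one derivative on $X$. Hence we must bound powers of the Markov operator $Pf(x)=\int f(gx)\,\dee\mu(g)$ on spaces of functions with up to $d/2$ derivatives. Assumption \ref{as:D} controls these powers on $L^2$, but a direct estimate on $H^r$ would introduce high moments of the derivative of $g$.

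We avoid these moments by using the integral operator $\K$ with kernel $\log|\langle\hat x,\hat y\rangle|$. Up to constants, $\K$ intertwines $P$ with the action of $\mu^\top$ on densities. The same identity underlies the solution of the cohomological equation by Benoist and Quint \cite{BQ}. Assumption \ref{as:D} therefore controls $P^n$ on the range of $\K$ as well, and by interpolation on a whole scale of spaces between this range and $L^2$. The scale is long enough because $\K$ gains $d/2$ derivatives. We read this gain from the known spectrum of the cosine transform \cite{OP,Zhang}, whose intertwining property goes back to \cite{AB}. It is the same kind of smoothing by curvature that Mattila and Sj\"olin \cite{MS} used for distance sets.

Two further ideas have precedents. The comparison of a discrete weak-disorder walk with a continuous one appears in \cite{Bourgain12}. Finite-time criteria that pass from continuous noise to all nearby laws are used for random diffeomorphisms in \cite{DD}.

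Section \ref{sec:app} verifies the assumptions in examples. Section \ref{sec:scale} constructs the scale of spaces, and Section \ref{sec:reg} proves Theorem \ref{thm:main}.

\section{Applications}\label{sec:app}

\subsection{Examples}

\subsubsection{Discretizations of continuous laws}

\begin{proposition}\label{prop:ac}
A compactly supported law with a bounded density with respect to Haar measure on $G$ is $s$-regular for every $s<d/2$.
\end{proposition}

By openness, every sufficiently fine discretization of such a law is $s$-regular. For instance, sample $A_1,\dots,A_\ell$ independently from the law. With probability tending to $1$ as $\ell\to\infty$, the exponents are $C^s$ functions of the weights and matrices near $\frac1\ell\sum_i\delta_{A_i}$.

\subsubsection{Weak noise and pairs of matrices}

\begin{proposition}\label{prop:weak}
Let $\xi$ be a bounded, centered random element of $\mathfrak{sl}_d(\R)$, and let $Z\in\mathfrak{sl}_d(\R)$. Suppose that $Z$ and the support of $\xi$ generate $\mathfrak{sl}_d(\R)$ as a Lie algebra. Then for every $s<d/2$, the law $\mu_\eps$ of $\exp(\eps\xi+\eps^2Z)$ is $s$-regular for all sufficiently small $\eps>0$.
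\end{proposition}

To obtain pairs, let $S$ be traceless and diagonal, with the numbers $S_{ii}-S_{jj}$, $i\neq j$, all distinct. Let $Z$ be skew-symmetric, with all off-diagonal entries nonzero. Polynomials in $\operatorname{ad}S$ isolate each entry of $Z$, so $S$ and $Z$ generate $\mathfrak{sl}_d(\R)$. Taking $\xi=\pm S$ with equal probabilities gives the pair
\[
A_\eps^\pm=\exp(\pm\eps S+\eps^2Z).
\]

Recall that a finite set of matrices has a dominated splitting of index $k$ exactly when the ratio of the $(k+1)$-th to the $k$-th singular value of its products decays exponentially in their length, uniformly \cite{BG}. In that case, the $k$-th and $(k+1)$-th eigenvalues of every product, ordered by modulus, have different moduli.

\begin{proposition}\label{prop:dom}
For small $\eps>0$, no pair near $(A_\eps^+,A_\eps^-)$ has a dominated splitting of any index.
\end{proposition}

\begin{proof}
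Let $\mathcal E_k$ be the set of matrices whose $k$-th and $(k+1)$-th eigenvalues form a non-real conjugate pair, with modulus different from that of all other eigenvalues. This set is open and meets $\SL_d(\R)$.

We have $A_\eps^+A_\eps^-=\exp(2\eps^2Z+O(\eps^3))$. Hence, for $v>0$ and as $\eps\to0$,
\[
(A_\eps^\pm)^{\lfloor v/\eps\rfloor}\to e^{\pm vS},\qquad (A_\eps^+A_\eps^-)^{\lfloor v/(2\eps^2)\rfloor}\to e^{vZ}.
\]
Since $Z$ is skew-symmetric, the closed semigroup generated by these limits also contains $e^{-vZ}$. It is therefore $\SL_d(\R)$. So for small $\eps$ and each $k$, some product of $A_\eps^+$ and $A_\eps^-$ lies in $\mathcal E_k$. This property persists for nearby pairs, and it excludes domination of index $k$.
\end{proof}

\subsection{Checking the conditions}\label{sec:check}

Write $|g|=\max(\|g\|,\|g^{-1}\|)$.

\begin{lemma}\label{lem:CD}
The functionals $\cC_\alpha$ and $\cD$ are submultiplicative under convolution. If $\nu_j\to\nu$ weakly and $\sup_j\int|g|^p\,\dee\nu_j<\infty$ for every $p$, then $\cC_\alpha(\nu_j)\to\cC_\alpha(\nu)$ and $\cD(\nu_j)\to\cD(\nu)$.
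\end{lemma}

\begin{proof}
For $\cC_\alpha$, submultiplicativity follows by conditioning on the matrix that acts first. For $\cD$, note that $\int J_g\,\dee\nu$ is the density of $\nu*m$, and that $\nu'*m\leq cm$ implies $\nu*\nu'*m\leq c\,\nu*m$. The same argument applies to transposes.

For continuity, we use the formula
\[
\frac{\dist(gx,gy)}{\dist(x,y)}=\frac{\|(\wedge^2\hat g)(\hat x\wedge\hat y)\|}{\|\hat x\wedge\hat y\|\,\|\hat g\hat x\|\,\|\hat g\hat y\|}.
\]
It shows that the integrands defining $\cC_\alpha$, as functions of $g$, are equicontinuous on compact sets and bounded by $C|g|^C$. The same is true of the integrands defining $\cD$. By the moment bound, the integrals converge uniformly in $x$ and $y$.
\end{proof}

We use the following classical fact.

\medskip\noindent\textbf{Contraction theorem.} \emph{Suppose that $\int|g|^p\,\dee\nu<\infty$ for some $p>0$, and that the Zariski closure of the group generated by the support of $\nu$ contains $\SL_d(\R)$. Then for each $k$ there are $\alpha\in(0,1]$ and $N\geq1$ with $\cC_\alpha(\nu^N)<1$.}
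\medskip

Indeed, the action on $\wedge^k\R^d$ is strongly irreducible and proximal by Goldsheid and Margulis \cite{GM}. The conclusion is then Le Page's estimate \cite[Part A, Chapter V, \S2]{BL}.

\begin{proof}[Proof of Proposition \ref{prop:ac}]
The support of $\mu$ has positive Haar measure, so it is Zariski dense. Thus Assumption \ref{as:C} holds for some $a>0$.

The law $\mu$ is dominated by a measure with a smooth, compactly supported density, and $g\mapsto gz$ is a submersion $G\to X$. Hence $\mu*\delta_z\leq C_0m$, with $C_0$ independent of $z\in X$. It follows that $\mu^n*m=\mu*(\mu^{n-1}*m)\leq C_0m$ for all $n\geq1$. The same holds for $\mu^\top$. So $\cD(\mu^n)$ is bounded, and Assumption \ref{as:D} holds for every $b>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Write $\E\,\xi\otimes\xi=\sum_iS_i\otimes S_i$, where the $S_i$ span the same space as the support of $\xi$. Let $\nu_T$ be the law at time $T$ of the diffusion
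\[
\dee h=\sum_iS_ih\circ\dee W_i+Zh\,\dee T,\qquad h(0)=I .
\]
By the central limit theorem on Lie groups \cite{SV}, $\mu_\eps^{\lfloor T/\eps^2\rfloor}\to\nu_T$ weakly as $\eps\to0$.

Since $\xi$ is centered, Taylor expansion gives
\[
\E\|\exp(\eps\xi+\eps^2Z)v\|^p\leq(1+C_p\eps^2)\|v\|^p\qquad(p\geq2).
\]
Also $\|g^{-1}\|\leq\|g\|^{d-1}$ on $\SL_d(\R)$. So all moments of $|g|$ stay bounded in this limit, and Lemma \ref{lem:CD} applies.

The $S_i$ generate a nonzero ideal of the Lie algebra generated by the $S_i$ and $Z$. That algebra is the simple algebra $\mathfrak{sl}_d(\R)$, so the ideal is all of it. This is H\"ormander's parabolic condition, both on $\SL_d(\R)$ and on $X$. By H\"ormander's theorem (see \cite{IK}), $\nu_1$ is absolutely continuous on $\SL_d(\R)$, and the induced diffusion on $X$ has a smooth, hence bounded, transition density at time $1$. The same applies to $\nu_T^\top$, which is the law of the diffusion with coefficients $S_i^\top$ and $Z^\top$. As in the previous proof, we obtain $\cD(\nu_T)\leq C_0$ for all $T\geq1$. The contraction theorem gives $\alpha$, $T_1$ and $a_0>0$ with $\cC_\alpha(\nu_{T_1})<e^{-a_0T_1}$.

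Given $b_0>0$, choose $T_2\geq1$ with $C_0<e^{b_0T_2/2}$. Put $N=\lfloor T_1/\eps^2\rfloor$ and $N'=\lfloor T_2/\eps^2\rfloor$. For small $\eps$,
\[
\cC_\alpha(\mu_\eps^N)<e^{-a_0T_1}\leq e^{-a_0\eps^2N},\qquad
\cD(\mu_\eps^{N'})<e^{b_0T_2/2}\leq e^{b_0\eps^2N'}.
\]
The assumptions therefore hold with $a=a_0\eps^2$ and $b=b_0\eps^2$. The ratio $b/a=b_0/a_0$ is as small as we wish.
\end{proof}

\section{Constructing the scale of spaces}\label{sec:scale}

Nothing in this section uses Assumptions \ref{as:C} and \ref{as:D}. The spaces $L^2$ and $H^r$ are taken on $(X,m)$.

\subsection{The logarithmic cosine transform}

Define
\[
\kappa(x,y)=\log|\langle\hat x,\hat y\rangle|,\qquad \K\psi(x)=\int\kappa(x,y)\psi(y)\,\dee m(y).
\]
Let $L^2=\bigoplus_\tau H_\tau$ be the decomposition into $\mathrm O(d)$-types recalled in Appendix \ref{app}. By Proposition \ref{prop:cos}, $\K$ acts on $H_\tau$ by a real scalar $\eta_\tau$, and
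\begin{equation}\label{eq:eta}
|\eta_\tau|\leq C(1+\tau_1)^{-d/2},\qquad \|f\|_{H^r}^2\asymp\sum_\tau(1+\tau_1)^{2r}\|f_\tau\|_{L^2}^2 .
\end{equation}
The eigenvalue $\eta_0$ on the constants is nonzero. Other eigenvalues may vanish.

For $0\leq\theta\leq1$, let $Y_\theta$ be the space of $f\in\bigoplus_{\eta_\tau\neq0}H_\tau$ for which
\[
\|f\|_\theta^2=\sum_{\eta_\tau\neq0}|\eta_\tau|^{-2\theta}\|f_\tau\|_{L^2}^2<\infty .
\]
These are weighted $\ell^2$ spaces, so they form a complex interpolation scale. They contain the constants, and $Y_1$ is dense in each of them. The space $Y_1$ is the range of $\K$ on $L^2$, and $Y_0$ is its closure in $L^2$. From \eqref{eq:eta},
\begin{equation}\label{eq:emb}
\|f\|_{H^{\theta d/2}}\leq C\|f\|_\theta,\qquad
\|\K\psi\|_{1-2\rho/d}\leq C\|\psi\|_{H^{-\rho}}\quad(0\leq\rho\leq d/2).
\end{equation}

Let $U_gf=f\circ g$, and let $V_g$ be the $L^2$ adjoint of $U_{g^\top}$. Put $\sigma(g,x)=\log\|\hat g\hat x\|$. Taking logarithms of absolute values in $\langle\hat g\hat x,\hat y\rangle=\langle\hat x,\hat g^\top\hat y\rangle$ gives
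\[
\sigma(g,x)+\kappa(gx,y)=\sigma(g^\top,y)+\kappa(x,g^\top y).
\]
Integrating against $\psi(y)\,\dee m(y)$, we obtain
\begin{equation}\label{eq:inter}
\sigma(g,\cdot)\int\psi\,\dee m+U_g\K\psi=\K V_g\psi+\int\sigma(g^\top,\cdot)\,\psi\,\dee m .
\end{equation}
The choice $\psi=1$ gives
\begin{equation}\label{eq:sigma}
\sigma(g,\cdot)=\K J_{g^\top}+\int\sigma(g^\top,\cdot)\,\dee m-\eta_0 .
\end{equation}
In particular, $g\mapsto\sigma(g,\cdot)$ is a smooth map from $G$ to $Y_1$.

\subsection{Operators on the scale}

\begin{definition}
Let $0\leq\rho\leq d/2$. A linear operator $T$ on $C^\infty(X)$ has \emph{order $\rho$ and size $M$} if $T1$ is constant and there is an operator $T'$ such that:
\begin{enumerate}
\item[(1)] $T\K\psi-\K T'\psi$ is constant for every smooth $\psi$ of mean zero;
\item[(2)] $\|T\|_{H^\rho\to L^2}\leq M$ and $\|T'\|_{L^2\to H^{-\rho}}\leq M$.
\end{enumerate}
\end{definition}

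\begin{lemma}\label{lem:scale}
If $T$ has order $\rho$ and size $M$, then
\[
\|Tf\|_{\theta-2\rho/d}\leq CM\|f\|_\theta\qquad\text{for all }\theta\in[2\rho/d,1].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:emb} and (2), property (1) extends to all $\psi\in L^2$ of mean zero.

First take $\theta=1$. Write $f=c+\K\psi$, where $c$ is constant, $\psi$ has mean zero, and $\|\psi\|_{L^2}\leq\|f\|_1$. By \eqref{eq:emb},
\[
\|\K T'\psi\|_{1-2\rho/d}\leq CM\|f\|_1,\qquad \|Tf\|_{L^2}\leq M\|f\|_{H^\rho}\leq CM\|f\|_1 .
\]
The function $Tf-\K T'\psi$ is constant, and these two bounds show that it is at most $CM\|f\|_1$ in absolute value. Hence $Tf\in Y_{1-2\rho/d}$, with the required bound.

Next take $\theta=2\rho/d$. Then $\|Tf\|_{L^2}\leq M\|f\|_{H^\rho}\leq CM\|f\|_\theta$. Moreover $Tf\in Y_0$, because $TY_1\subset Y_0$, the space $Y_1$ is dense in $Y_\theta$, and $Y_0$ is closed in $L^2$.

The remaining values of $\theta$ follow by interpolation.
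\end{proof}

For a compactly supported law $\nu$, define
\[
P_\nu=\int U_g\,\dee\nu(g),\qquad \varphi_\nu=\int\sigma(g,\cdot)\,\dee\nu(g).
\]
By \eqref{eq:inter}, property (1) holds for $T=P_\nu$ with $T'=\int V_g\,\dee\nu=(P_{\nu^\top})^*$.

\begin{lemma}\label{lem:power}
For all $\theta\in[0,1]$, we have $\|P_\nu\|_{Y_\theta\to Y_\theta}\leq C\,\cD(\nu)^{1/2}$, with $C$ independent of $\nu$.
\end{lemma}

\begin{proof}
By Jensen's inequality,
\[
\|P_\nu f\|_{L^2}^2\leq\iint|f|^2J_g\,\dee m\,\dee\nu(g)\leq\cD(\nu)\|f\|_{L^2}^2 .
\]
The same bound holds for $P_{\nu^\top}$, and hence for its adjoint. So $P_\nu$ has order $0$ and size $\cD(\nu)^{1/2}$, and Lemma \ref{lem:scale} applies.
\end{proof}

From now on, write $d/2=r+\beta$, where $r$ is an integer and $\beta\in\{\frac12,1\}$.

\begin{lemma}\label{lem:der}
Let $\mu_t$ be a smooth family, and put $P_t=P_{\mu_t}$ and $\varphi_t=\varphi_{\mu_t}$. For every multi-index $\gamma$ with $|\gamma|\leq r$:
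\begin{enumerate}
\item[(a)] $\partial_t^\gamma P_t$ has order $|\gamma|$ and size $C$;
\item[(b)] $\partial_t^\gamma P_t-\partial_t^\gamma P_{t'}$ has order $|\gamma|+\beta$ and size $C|t-t'|^\beta$.
\end{enumerate}
Moreover, $t\mapsto\varphi_t$ is a smooth map into $Y_1$, with bounded derivatives of each order.
\end{lemma}

\begin{proof}
Property (1), and the constancy of $T1$, are preserved under taking derivatives and differences in $t$. It remains to check (2).

By the chain rule, $\partial_t^\gamma(w_tU_{g_t})$ is $U_{g_t}$ composed with a differential operator of order at most $|\gamma|$. The coefficients of that operator are bounded uniformly in $(t,\omega)$. Hence $\|\partial_t^\gamma P_t\|_{H^{|\gamma|}\to L^2}\leq C$ for every $\gamma$.

The difference in (b) therefore has norm at most $C$ from $H^{|\gamma|}$ to $L^2$. By the mean value inequality, it has norm at most $C|t-t'|$ from $H^{|\gamma|+1}$ to $L^2$. Interpolation bounds its norm from $H^{|\gamma|+\beta}$ to $L^2$ by $C|t-t'|^\beta$.

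The same estimates hold for the smooth family $\mu_t^\top$. Their adjoints are the required bounds on $T'$. The last assertion follows from \eqref{eq:sigma}.
\end{proof}

\section{Regularity of the exponents}\label{sec:reg}

Let $\mu$ satisfy Assumptions \ref{as:C} and \ref{as:D}, and let $\Sigma\subset G$ be a compact set containing its support. By Lemma \ref{lem:CD}, there are a neighborhood $\cU$ of $\mu$ in $\cP(\Sigma)$ and a constant $C$ such that
\begin{equation}\label{eq:unif}
\cC_\alpha(\nu^n)\leq Ce^{-an},\qquad\cD(\nu^n)\leq Ce^{bn}\qquad(\nu\in\cU,\ n\geq0).
\end{equation}
Since $P_\nu^n=P_{\nu^n}$, Lemma \ref{lem:power} gives
\begin{equation}\label{eq:powers}
\|P_\nu^n\|_{Y_\theta\to Y_\theta}\leq Ce^{bn/2}\qquad(\nu\in\cU,\ n\geq0,\ 0\leq\theta\leq1).
\end{equation}
We approximate $\Lambda_k(\nu)$ by
\[
u_n(\nu)=\int P_\nu^n\varphi_\nu\,\dee m .
\]

\subsection{Exponential convergence in the uniform norm}

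\begin{lemma}\label{lem:conv}
For $\nu\in\cU$, we have $|u_{n+1}(\nu)-u_n(\nu)|\leq Ce^{-an}$ and $u_n(\nu)\to\Lambda_k(\nu)$.
\end{lemma}

\begin{proof}
The functions $\varphi_\nu$ are uniformly Lipschitz, and $\dist\leq\dist^\alpha\leq1$. So the oscillation of $P_\nu^n\varphi_\nu$ on $X$ is at most $C\,\cC_\alpha(\nu^n)\leq Ce^{-an}$. The first claim follows, since
\begin{equation}\label{eq:diff}
u_{n+1}(\nu)-u_n(\nu)=\int(P_\nu-I)P_\nu^n\varphi_\nu\,\dee m .
\end{equation}

It remains to identify the limit. The cocycle identity $\sigma(gh,x)=\sigma(g,hx)+\sigma(h,x)$ gives
\[
\sum_{j<n}u_j(\nu)=\iint\sigma(g,x)\,\dee m(x)\,\dee\nu^n(g).
\]
Let $y$ be the span of the top $k$ right singular vectors of $g$. Then
\[
\|\hat g\|\,|\langle\hat x,\hat y\rangle|\leq\|\hat g\hat x\|\leq\|\hat g\| .
\]
Hence $\int\sigma(g,x)\,\dee m(x)$ differs from $\log\|\hat g\|$ by at most $|\eta_0|$. The Ces\`aro means of $u_n(\nu)$ thus tend to $\Lambda_k(\nu)$, and so does the convergent sequence $u_n(\nu)$ itself.
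\end{proof}

\subsection{Slow growth of $d/2$ derivatives}

\begin{lemma}\label{lem:growth}
Let $\mu_t$ be a smooth family with $\mu_t\in\cU$ for all $t$ in a ball $B$. Then
\[
\|u_n(\mu_t)\|_{C^{r,\beta}(B)}\leq C(n+1)^{r+1}e^{bn/2}.
\]
\end{lemma}

\begin{proof}
Let $|\gamma|\leq r$. By the Leibniz rule, $\partial_t^\gamma u_n(\mu_t)$ is a sum of $(n+1)^{|\gamma|}$ terms of the form
\begin{equation}\label{eq:chain}
\int(\partial_t^{\gamma_1}P_t)\cdots(\partial_t^{\gamma_n}P_t)\,\partial_t^{\gamma_{n+1}}\varphi_t\,\dee m,
\qquad\gamma_1+\dots+\gamma_{n+1}=\gamma .
\end{equation}
At most $r$ of the operators are differentiated. The others form at most $r+1$ powers of $P_t$, whose exponents add up to at most $n$.

We estimate the product from right to left, starting with $\partial_t^{\gamma_{n+1}}\varphi_t\in Y_1$. By \eqref{eq:powers}, a power $P_t^j$ keeps the index $\theta$ and costs a factor $Ce^{bj/2}$. By Lemmas \ref{lem:scale} and \ref{lem:der}, an operator $\partial_t^{\gamma_i}P_t$ lowers $\theta$ by $2|\gamma_i|/d$ and costs a constant. The total loss is at most $2r/d<1$, so the index stays in $[0,1]$. Since $Y_\theta\subset L^2$, the term \eqref{eq:chain} is at most $Ce^{bn/2}$.

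To compare \eqref{eq:chain} at $t$ and $t'$, change the parameter in one factor at a time. This produces $n+1$ terms, each containing exactly one difference. A difference of operators lowers $\theta$ by an additional $2\beta/d$ and costs $C|t-t'|^\beta$. A difference of the last factor has norm at most $C|t-t'|^\beta$ in $Y_1$. The undifferentiated operators now form at most $r+2$ powers of $P_t$ or $P_{t'}$. The total loss is at most $2(r+\beta)/d=1$, so the index again stays in $[0,1]$. Each term is therefore at most $C|t-t'|^\beta e^{bn/2}$. Summing the terms proves the lemma.
\end{proof}

\subsection{Proof of the main theorem}

We use the standard interpolation inequality on a ball,
\begin{equation}\label{eq:holder}
\|F\|_{C^s}\leq C\|F\|_{C^0}^{1-2s/d}\,\|F\|_{C^{r,\beta}}^{2s/d},\qquad0<s<d/2 .
\end{equation}
Note that $s<s_*$ is equivalent to
\[
c_s:=a\Big(1-\frac{2s}d\Big)-\frac b2\cdot\frac{2s}d>0 .
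\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (i).} Take $\Sigma$ to contain the supports of all the $\mu_t$. The map $t\mapsto\mu_t$ is weakly continuous, so $\mu_t\in\cU$ on some ball $B$ about $0$. Lemmas \ref{lem:conv} and \ref{lem:growth}, together with \eqref{eq:holder}, give
\[
\|u_{n+1}(\mu_t)-u_n(\mu_t)\|_{C^s(B)}\leq C(n+1)^{r+1}e^{-c_sn}.
\]
For $s<s_*$ this is summable. Hence $u_n(\mu_t)$ converges in $C^s(B)$, and its limit is $\Lambda_k(\mu_t)$.

\medskip\noindent\emph{Part (ii).} Fix $1<s<s_*$ and $\nu,\nu'\in\cU$. The expression
\[
\Delta_n(\nu_0,\dots,\nu_{n+1})=\int(P_{\nu_0}-I)P_{\nu_1}\cdots P_{\nu_n}\varphi_{\nu_{n+1}}\,\dee m
\]
is affine in each argument. By \eqref{eq:diff}, it equals $u_{n+1}(\nu)-u_n(\nu)$ when all the arguments are $\nu$. Changing the arguments one at a time gives
\[
\Delta_n(\nu',\dots,\nu')-\Delta_n(\nu,\dots,\nu)=\sum_{j=0}^{n+1}\int F_{n,j}\,\dee(\nu'-\nu),
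\]
where
\[
F_{n,j}(g)=\Delta_n(\nu',\dots,\nu',\delta_g,\nu,\dots,\nu)
\]
and $\delta_g$ is in position $j$.

Cover $\Sigma$ by finitely many open balls of matrices whose closures lie in $G$. On each ball we have two bounds.

First, $|F_{n,j}|\leq Ce^{-an}$. This follows as in Lemma \ref{lem:conv}, from \eqref{eq:unif}, the submultiplicativity of $\cC_\alpha$, and the bound $\cC_\alpha(\delta_g)\leq C$.

Second, $\|F_{n,j}\|_{C^{r,\beta}}\leq Ce^{bn/2}$. To see this, apply Lemmas \ref{lem:scale} and \ref{lem:der} to the smooth family $g\mapsto\delta_g$ in position $j$. The remaining operators are powers of $P_\nu$ and $P_{\nu'}$, which are bounded by \eqref{eq:powers}.

By \eqref{eq:holder}, the $C^1$ norm of $F_{n,j}$ on each ball is at most $Ce^{-c_sn}$. Hence its Lipschitz constant on $\Sigma$ is also at most $Ce^{-c_sn}$. Finally, $u_0(\nu)$ is the integral of a fixed smooth function against $\nu$. Summing over $j$ and $n$, we conclude that
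\[
|\Lambda_k(\nu')-\Lambda_k(\nu)|\leq C\Big(1+\sum_{n\geq0}(n+2)e^{-c_sn}\Big)W_1(\nu,\nu').\qedhere
\]
\end{proof}

\appendix
\section{The cosine transform on Grassmannians}\label{app}

Put $p=\min(k,d-k)$. The space $L^2(X)$ is the orthogonal sum of pairwise inequivalent irreducible $\mathrm O(d)$-modules $H_\tau$. They are indexed by integers $\tau_1\geq\dots\geq\tau_p\geq0$, and $H_\tau$ has highest weight $(2\tau_1,\dots,2\tau_p,0,\dots,0)$. The module $H_0$ consists of the constants. The Laplacian acts on $H_\tau$ by a scalar of size comparable to $\tau_1^2$, which gives the second statement in \eqref{eq:eta}.

We use the following result, in which $(c)_n=c(c+1)\cdots(c+n-1)$.

\begin{theorem}[\cite{OP}; see also \cite{Zhang}]\label{thm:OP}
For $\operatorname{Re}z>-1$, the kernel $|\langle\hat x,\hat y\rangle|^z$ is integrable in $y$. The corresponding integral operator acts on $H_\tau$ by the scalar
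\[
c_\tau(z)=c_0(z)\,(-1)^{\tau_1+\dots+\tau_p}\prod_{j=1}^p
\frac{\big(\frac{1-j-z}2\big)_{\tau_j}}{\big(\frac{d+1-j+z}2\big)_{\tau_j}},
\qquad c_0(z)=\int|\langle\hat x,\hat y\rangle|^z\,\dee m(y).
\]
\end{theorem}

In \cite{OP} the formula is written with Siegel gamma functions, and the exponent is shifted by $d/2$. The case $k>d/2$ reduces to $k\leq d/2$, because the kernel is unchanged when $x$ and $y$ are replaced by their orthogonal complements.

\begin{proposition}\label{prop:cos}
The operator $\K$ acts on $H_\tau$ by a real scalar $\eta_\tau$, with $\eta_0<0$ and $|\eta_\tau|\leq C(1+\tau_1)^{-d/2}$.
\end{proposition}

\begin{proof}
Since $|\langle\hat x,\hat y\rangle|^z$ is integrable for $z$ near $0$, the function $\kappa(x,\cdot)$ lies in $L^2$, and we may differentiate under the integral sign. Thus $\eta_\tau=c_\tau'(0)$. In particular $\eta_0=\int\kappa(x,y)\,\dee m(y)<0$.

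Let $\tau\neq0$, so that $\tau_1\geq1$. The numerator with $j=1$ is
\[
(-z/2)_{\tau_1}=-\frac z2\,(\tau_1-1)!+O(z^2).
\]
Since $c_0(0)=1$, it follows that
\[
|\eta_\tau|=\frac{(\tau_1-1)!}{2\,(d/2)_{\tau_1}}\prod_{j=2}^p
\frac{\big|\big(\frac{1-j}2\big)_{\tau_j}\big|}{\big(\frac{d+1-j}2\big)_{\tau_j}} .
\]
For $j\leq p\leq d/2$ and $i\geq0$, we have $|\frac{1-j}2+i|\leq\frac{d+1-j}2+i$. So the product is at most $1$, and
\[
|\eta_\tau|\leq\frac{\Gamma(\tau_1)\,\Gamma(d/2)}{2\,\Gamma(\tau_1+d/2)}\leq C\tau_1^{-d/2}.\qedhere
\]
\end{proof}

\end{document}
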